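\documentclass[letterpaper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Mp}{\mathrm{M}^+}
\newcommand{\Mm}{\mathrm{M}^-}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\lmax}{\lambda_{\max}}

\title{Persistent singularities for fully nonlinear elliptic and integro-differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of uniformly elliptic equations can be singular in a stable way. We construct an operator in dimension three such that every solution of every nearby equation, with boundary values uniformly close to $xyz$, fails to be twice differentiable at some point. It follows that generic regularity fails, even for analytic operators, that Isaacs equations with finitely many controls have nonclassical solutions, and that viscosity solutions cannot in general be approximated by classical solutions of nearby differential equations. We also obtain persistent singularities for integro-differential equations with smooth kernels and order close to two.
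\end{abstract}

\section{Introduction}

Fully nonlinear elliptic equations describe the value of a stochastic game. When two players with opposite interests steer a diffusion, the value function solves an Isaacs equation
\begin{equation}\label{e:isaacs}
F(D^2u)=\sup_i\inf_j\big(\tr(a_{ij}D^2u)+f_{ij}\big)=0 ,
\end{equation}
and every uniformly elliptic $F$ can be written in this way. When they steer a jump process, the linear operators in \eqref{e:isaacs} become integro-differential operators of order $\sigma\in(0,2)$. This is the setting of Caffarelli and Silvestre \cite{CS1}. In both cases the general theory shows that solutions are $C^{1,\alpha}$ for some small $\alpha>0$ \cite{CC,CS1}.

Solutions of \eqref{e:isaacs} are classical if $F$ is convex or concave, by the Evans--Krylov theorem, and in dimension two \cite{Ni}. Nadirashvili and Vl\u{a}du\c{t} \cite{NV1} showed that this is false in general. Their method starts from one special function and builds an equation around it. It leaves open whether a singularity is an accident, which the slightest change in the problem would remove. There are three natural forms of this question.

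The first concerns the boundary values. For area minimizing hypersurfaces and for the obstacle problem, a generic perturbation of the data removes the singularities in low dimensions \cite{HS,FRS}, and one may hope for the same here. The second concerns the controls. Every operator is a limit of operators \eqref{e:isaacs} in which both players have finitely many choices. Cabr\'e and Caffarelli \cite{CaC} proved that solutions are classical for a class that includes the games built from three linear operators, and one may ask whether every finite game has this property. The third concerns approximation. Caffarelli and Silvestre \cite{CS3} approximated any equation \eqref{e:isaacs} by \emph{integro-differential} equations with $C^2$ solutions, and Fern\'andez-Real \cite{FR} found smooth approximations for nonlocal equations. Krylov \cite{Kr} found approximating \emph{differential} equations, but their solutions are only known to be $C^{1,1}$. One would like differential approximations with $C^2$ solutions.

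We answer all three questions in the negative. We prove the following, in dimension three.
\begin{itemize}
\item There is a uniformly elliptic operator $F$ such that every solution of every nearby equation, with boundary values near $xyz$, fails to be twice differentiable at some point (Theorem \ref{t:main}). Nearness is measured in the uniform norm only, and the perturbed operator may depend on the position.
\item For some real analytic operator, an open set of boundary values produces nonclassical solutions (Corollary \ref{c:generic}).
\item The same holds for some Isaacs operator with finitely many controls (Corollary \ref{c:finite}).
\item There is a viscosity solution that is not a limit of classical solutions of approximating equations. No $C^2$ function near it makes $F(D^2u)$ uniformly small (Corollary \ref{c:gap}).
\item For every $\alpha\in(0,1)$ there are persistent singularities at which the solution is not $C^{1,\alpha}$, both for second order equations (Theorem \ref{t:blowup}) and for the integro-differential equations of \cite{CS1} with $\sigma$ close to $2$ (Theorem \ref{t:nonlocal}).
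\end{itemize}

The closest earlier results are the singular solutions of Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NV1,NTV,NV2}, in dimension five and higher, and the large singular sets of Chu \cite{Chu}, whose paper also reviews the subject. In the opposite direction, Savin \cite{Sa} proved that for smooth $F$ the solutions close to a quadratic one are smooth. Our theorem gives an open set of problems with the contrary behavior. We build our own singular solution because the proof of stability needs its particular shape. What we claim as new is the persistence and its consequences, rather than the existence of a singular solution.

Several ideas are borrowed. Recovering an operator from a function whose Hessians have indefinite differences is the method of \cite{NV1}. Producing a large Hessian by a Legendre transform goes back to work on the special Lagrangian equation \cite{NV3,WY,MS}. Safonov \cite{Saf} used strongly anisotropic coefficients in dimension three to show that the H\"older estimate for linear equations cannot be improved. The iteration by compactness follows the scheme of \cite{CC,Sa}.

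The mechanism of stability is as follows. Our singular solution $U$ is self-similar, and on a thick shell around the origin it equals $xyz$ plus a quadratic form. On this shell we are free to choose the linearized operator among all diagonal ones. We choose it so that all its solutions are nearly multilinear, that is, nearly in the span of $1,x,y,z,xy,yz,zx,xyz$. These eight functions are exactly the variations of $U$ produced by the symmetries of the equation: adding an affine function, translating and dilating. A solution close to $U$ therefore contains a smaller and more accurate copy of $U$, and this leaves room to perturb the equation at every scale.

We prove persistence only in dimension three, the lowest in which it is possible. The ellipticity ratios we obtain are large and we do not estimate them.

The paper is arranged as follows. Section two fixes the notation. Section three introduces the functions that solve some elliptic equation in a robust way. In section four we construct one of them that amplifies the Hessian, and in section five we repeat it at all scales to obtain $U$. Section six contains the linear estimate, and in section seven we define the operator. Section eight shows that the approximation by $U$ improves at a smaller scale. The results for second order equations are in section nine, and those for integro-differential equations are in section ten.

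\section{Definitions}

We write points of $\R^3$ as $p=(x,y,z)=(w,z)$ and identify $w=(x,y)$ with $x+iy$. Two polynomials appear throughout:
\[ J=\tfrac12(x^2-y^2),\qquad T=xyz . \]
We fix a smooth even function $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

All matrices are symmetric, $|M|$ is the Frobenius norm, and $\lmax(M)$ is the largest eigenvalue. A matrix is \emph{indefinite} if it has a positive and a negative eigenvalue. If $M$ is not indefinite, then $M_{ij}^2\le M_{ii}M_{jj}$ for all $i,j$. In particular,
\begin{equation}\label{e:test}
\text{if $M_{11}+M_{22}=0$ and some entry other than $M_{33}$ is nonzero, then $M$ is indefinite.}
\end{equation}

The Pucci operators $\Mp(M)$ and $\Mm(M)$ are the supremum and the infimum of $\tr(aM)$ over $\lambda I\le a\le\Lambda I$. A continuous function $G(M,p)$ has \emph{ellipticity constants} $\lambda,\Lambda$ if
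\[ \Mm(N)\le G(M+N,p)-G(M,p)\le\Mp(N). \]
Solutions are continuous viscosity solutions. We use the following facts, for which we refer to \cite{CC} and, for existence, to \cite{CIL}.
\begin{itemize}
\item Bounded families of functions with $\Mp(D^2u)\ge-C$ and $\Mm(D^2u)\le C$ are locally equicontinuous.
\item Solutions pass to the limit when the functions and the operators converge locally uniformly.
\item If $F$ does not depend on $p$, the difference $v$ of two solutions satisfies $\Mm(D^2v)\le0\le\Mp(D^2v)$, and the Dirichlet problem in a ball has a unique solution for continuous data.
\end{itemize}

We say that $u$ is \emph{twice differentiable at $p$} if it differs from a quadratic polynomial by $o(r^2)$ in $B_r(p)$. It is \emph{$C^{1,\alpha}$ at $p$} if it differs from an affine function by $O(r^{1+\alpha})$ in $B_r(p)$.

\section{Hyperbolic functions}

Two different Hessians of solutions to the same uniformly elliptic equation have an indefinite difference. We need a form of this property that survives small perturbations.

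\begin{definition}
A function $u$ of class $C^3$ near a set $E$ is \emph{hyperbolic} on $E$ if
\begin{itemize}
\item[(H1)] $D^2u(p)-D^2u(q)$ is indefinite for all $p\ne q$ in $E$,
\item[(H2)] $D^2\partial_eu(p)$ is indefinite for all $p\in E$ and $e\ne0$.
\end{itemize}
\end{definition}

The property is preserved by adding a quadratic polynomial, by multiplying by a nonzero constant, and by linear changes of variables.

\begin{lemma}\label{l:open}
Let $E$ be compact, let $\Omega$ be a bounded neighborhood of $E$, and let $\mathcal F\subset C^3(\overline\Omega)$ be a compact family of functions that are hyperbolic on $E$. There is $c>0$ such that every $v$ within distance $c$ of $\mathcal F$ is hyperbolic on $E$ and satisfies
\[ \lmax\big(D^2v(p)-D^2v(q)\big)\ge c|p-q|\qquad\text{for }p,q\in E. \]
\end{lemma}

\begin{proof}
Otherwise there are $v_k\to u\in\mathcal F$ such that either $\lmax(D^2v_k(p_k)-D^2v_k(q_k))\le|p_k-q_k|/k$ with $p_k\ne q_k$, or $D^2\partial_{e_k}v_k(p_k)\le0$ with $|e_k|=1$. In the first case we divide by $|p_k-q_k|$. Along a subsequence, the limit contradicts (H1) or (H2) for $u$.
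\end{proof}

For a smooth curve $g:\R\to\mathbb C$ we set
\[ P_g(w,z)=\tfrac12\re\big(g(z)w^2\big). \]
For example, $P_{k-iz}=kJ+T$ when $k$ is real.

\begin{lemma}\label{l:curve}
If $g$ is injective and $g'$ does not vanish, then $P_g$ is hyperbolic on $\R^3$.
\end{lemma}

\begin{proof}
The matrix $M=D^2P_g$ satisfies $M_{11}+M_{22}=0$, $M_{11}-iM_{12}=g(z)$ and $M_{13}-iM_{23}=g'(z)w$. The map $(w,z)\mapsto(g(z),g'(z)w)$ is injective and so is its differential. Both conditions follow from \eqref{e:test}.
\end{proof}

Now let $f$ be smooth in $\R^3$, and assume that $f_{11}$ and $-f_{22}$ have a positive lower bound on each horizontal plane. On each such plane the map $w\mapsto(f_x,-f_y)$ is strongly monotone. Hence $(w,z)\mapsto(\omega,z)=(\nabla_wf,z)$ is a diffeomorphism of $\R^3$, and we can define the partial Legendre transform
\[ \hat f(\omega,z)=\omega\cdot w-f(w,z). \]
Its Hessian is $\widehat{D^2f}$, where
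\begin{equation}\label{e:hat}
\hat M=\begin{pmatrix}A^{-1}&-A^{-1}v\\-v^tA^{-1}&v^tA^{-1}v-M_{33}\end{pmatrix}
\qquad\text{for}\qquad M=\begin{pmatrix}A&v\\v^t&M_{33}\end{pmatrix}.
\end{equation}
In particular
\begin{equation}\label{e:diag}
\frac1{\hat f_{11}}=f_{11}+\frac{f_{12}^2}{|f_{22}|},\qquad -\frac1{\hat f_{22}}=|f_{22}|+\frac{f_{12}^2}{f_{11}} .
\end{equation}
If $\re g>0$ and $f=P_g$, then $\omega=\overline{gw}$ and $\hat f=P_{1/\bar g}$.

\begin{lemma}\label{l:legendre}
If $f$ is hyperbolic on a slab $\{|z|\le Z\}$, then so is $\hat f$.
\end{lemma}

\begin{proof}
The map $M\mapsto\hat M$ is an involution of the set $\{M_{11}>0>M_{22}\}$. As quadratic forms,
\[ \hat M[\omega,z]=\max_x\min_y\big(2\,\omega\cdot w-M[w,z]\big), \]
so it reverses the order. Thus $\hat M$ and $\hat N$ are comparable if and only if $M$ and $N$ are, which gives (H1). The differential of the map sends $N$ to the form $-N[A^{-1}(\omega-vz),z]$. This is congruent to $-N$, which gives (H2).
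\end{proof}

\section{A special function}

Here we modify $T$ inside the unit ball, keeping it hyperbolic, so that near the origin it looks like a large multiple of itself. We fix $\alpha\in(0,1]$. For small $\eps>0$ we set
\begin{equation}\label{e:param}
K=\frac1\eps-1,\qquad \rho=\eps^{2/(2-\alpha)},\qquad \mu=\rho^{\alpha-1}=\frac{\rho}{\eps^2}\ge1 .
\end{equation}
Note that $K/\mu\to\infty$ as $\eps\to0$.

\begin{prop}\label{p:special}
There is a constant $C_0$ and, for every small $\eps$, a smooth function $V$ on $\R^3$ with the following properties, where
\[ \bar V(p)=\frac{V(\rho p)-K\rho^2J(p)}{\mu\rho^2}. \]
\begin{itemize}
\item[(a)] $V$ is hyperbolic on $\R^3$, even in $w$, and equal to $T$ outside $B_{3/4}$.
\item[(b)] At each point of $B_1$, either $|D^2V|\le C_0$, or $V_{11}\ge\frac12$ and $V_{22}\le-\frac12$.
\item[(c)] $\bar V_{11}\le0\le\bar V_{22}$ in $\R^3$.
\item[(d)] $\bar V\to T$ in $C^3_{loc}(\R^3)$ as $\eps\to0$.
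\item[(e)] For every $C_*\ge1$ there is an $L$ such that, for all small $\eps$, the matrix $D^2\bar V(p)-M$ is indefinite whenever $|p|\ge L$ and $|M|\le C_*$.
\end{itemize}
\end{prop}

We will obtain $V$ from the Legendre transform of a function $f$ for which $D^2_wf$ is almost singular at the origin. Fix an even integer $d\ge6$ such that $\frac2{d-2}<\frac\alpha{2-\alpha}$. Until further notice, $c$ and $C$ depend only on $d$.

\begin{lemma}\label{l:psi}
There is a smooth even function $\psi$ on $\R^2$, equal to $J$ for $|w|\ge1$ and to a homogeneous polynomial of degree $d$ near the origin, such that
\[ \min(\psi_{11},-\psi_{22})\ge c\min(|w|^{d-2},1). \]
\end{lemma}

\begin{proof}
Take an even function $Y\in C_c^\infty(-1,1)$ with $Y(t)=t^d-t^2/2$ near $0$ and $Y''>-1$ for $t\ne0$. To find it, prescribe $Y''$ on a short interval around $0$, and restore the conditions $Y(1)=Y'(1)=0$ by a small correction of $Y''$ in $(\frac12,1)$. For large $L$ let
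\[ \psi^0=J+Y(x)\chi(y/L)-Y(y)\chi(x/L). \]
Then $\psi^0_{11}=1+Y''(x)\chi(y/L)$ for $|x|\le1$, and $\psi^0_{11}\ge1-CL^{-2}$ for $|x|\ge1$. So $\psi^0_{11}\ge0$, with equality only at points with $x=0$ and $|y|\le2L$. Near the origin $\psi^0=x^d-y^d$.

The function $\psi^1=(x^2y^{d-2}-x^{d-2}y^2)\chi(|w|/4L)$ has $\psi^1_{11}=2y^{d-2}$ at those points. Hence $\psi=\psi^0+c\psi^1$, with $c$ small, satisfies the bound for $\psi_{11}$. This follows from homogeneity near the origin and from compactness elsewhere. The bound for $\psi_{22}$ follows from $\psi(y,x)=-\psi(x,y)$. Finally we replace $\psi$ by $R^{-2}\psi(R\,\cdot)$ with $R$ large.
\end{proof}

For $s\in[0,1]$ consider the curves
\[ g_s(z)=\frac{k_s(z)-iz}{1+z^2},\qquad k_s(z)=1-s\chi(4z)(1-2z^2). \]
They agree with the circle $g_0=1/(1+iz)$ for $|z|\ge\frac12$, and $g_1$ passes through the origin. The imaginary part of $g_s$ has nonzero derivative for $|z|<1$, and it takes the same value only at $z$ and $1/z$. For $0<|z|<1$ the real parts at these two points differ, because $k_s(z)>z^2$. So Lemma \ref{l:curve} applies to every $g_s$.

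We pass from $g_0$ to $g_1$ slowly as $|w|$ decreases. Let $\delta>0$ be small and $r_0=\frac12e^{-2/\delta^2}$. Set $s(w)=1$ for $|w|\le r_0$ and $s(w)=\chi(\delta^2\log(|w|/r_0))$ for $|w|\ge r_0$. Then $s=0$ for $|w|\ge\frac12$, and $|D^js|\le C\delta^2|w|^{-j}$ for $1\le j\le3$. For $0<\eps\le\delta/4$ we define
\begin{equation}\label{e:f}
f=\frac{T+k_{s(w)}(z)J}{1+z^2}+s(w)\chi(4z)\Big(\eps J+(\delta-\eps)\,r_0^2\,\psi(w/r_0)\Big).
\end{equation}
This function is even in $w$, and it equals $P_{g_0}$ outside the cylinder $\CC=\{|w|\le\frac12,\ |z|\le\frac12\}$.

\begin{lemma}\label{l:est}
Let $\delta$ be small and $b(w)=\delta\min(|w/r_0|^{d-2},1)$. In $\CC$ we have $|D^2f|\le C$. Where $|z|\le\frac14$,
\begin{gather}
\min(f_{11},-f_{22})\ge\eps+\frac{2z^2}{1+z^2}+c\,b(w),\label{e:lower}\\
\Big|f_{12}-\frac z{1+z^2}\Big|+|f_{11}+f_{22}|\le C\,b(w).\label{e:upper}
\end{gather}
In the rest of $\CC$, $\min(f_{11},-f_{22})\ge\frac1{10}$.
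\end{lemma}

\begin{proof}
The bound on $D^2f$ is clear from \eqref{e:f}. Let $|z|\le\frac14$. If $|w|\le r_0$, then $s=1$ and $k_s=2z^2$, and both inequalities follow from Lemma \ref{l:psi}. If $|w|\ge r_0$, the last bracket in \eqref{e:f} is $\delta J$, and the terms containing derivatives of $s$ are $O(\delta^2)$. Up to such errors, $f_{12}=z/(1+z^2)$ and
\[ f_{11}=-f_{22}=\frac{2z^2+(1-s)(1-2z^2)}{1+z^2}+\delta s\ge\frac{2z^2}{1+z^2}+\delta . \]
For $\frac14\le|z|\le\frac12$ we use that $k_s/(1+z^2)\ge\frac2{17}$.
\end{proof}

\begin{lemma}\label{l:fhyp}
Given $Z$, the function $f$ is hyperbolic on $\{|z|\le Z\}$ if $\delta$ is small enough, for all $\eps\le\delta/4$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $Z$. Let $f^r(w,z)=r^{-2}f(rw,z)$, and let $s(r)$ be the value of $s$ on $|w|=r$. We have $|D^j\psi|\le C|w|^{2-j}$ for $j\le3$. Therefore, for every $\tau\in(0,1]$ and $r>0$,
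\begin{equation}\label{e:close}
\|f^r-P_{g_{s(r)}}\|_{C^3}\le C(\tau)\,\delta\qquad\text{on }\{\tau/2\le|w|\le2,\ |z|\le Z+1\}.
\end{equation}
For $r=r_0$ the same bound holds on $\{|w|\le2,\ |z|\le Z+1\}$. Taking $\tau=1$ and $\delta$ small, we get in the slab
\[ |f_{11}+f_{22}|\le C\delta,\quad|D_w^2f|\le C,\quad c|w|\le|\nabla_wf_z|\le C|w|,\quad|f_{zz}|\le C|w|^2 . \]

Let $p\ne q$ be points of the slab with $r=|w_p|\ge|w_q|$, and fix $\tau=c/(2C)$ with these constants. Suppose first that $|w_q|<\tau r$. Let $M$ be the difference of the Hessians of $f^r$ at the two rescaled points. Then $|M|\le C$, $|M_{11}+M_{22}|\le C\delta$ and $|(M_{13},M_{23})|\ge c/2$. By \eqref{e:test} and compactness, $M$ is indefinite if $\delta$ is small.

If $|w_q|\ge\tau r>0$, we use \eqref{e:close} and apply Lemma \ref{l:open} to the compact family $\{P_{g_s}\}$. This also proves (H2) away from the axis. On the axis we argue in the same way with $f^{r_0}$.
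\end{proof}

\begin{proof}[Proof of Proposition \ref{p:special}]
By Lemma \ref{l:est}, $\hat f$ is well defined. We let $V=\hat f-J$. The diffeomorphism $(\nabla_wf,z)$ agrees with $(\overline{g_0w},z)$ outside $\CC$, so it maps $\CC$ into $B_{3/4}$. Outside the image of $\CC$ we have $\hat f=P_{1-iz}=J+T$.

We begin with (b). Consider a point of $\CC$ where $|z|\le\frac14$ and $\max(f_{11},-f_{22})\le\frac18$. By \eqref{e:lower}, \eqref{e:upper} and the inequality $\frac{(u_1+u_2)^2}{v_1+v_2}\le\frac{u_1^2}{v_1}+\frac{u_2^2}{v_2}$,
\[ \frac{f_{12}^2}{\min(f_{11},-f_{22})}\le\frac12+C\delta . \]
So \eqref{e:diag} gives $\hat f_{11}\ge\frac32$ and $\hat f_{22}\le-\frac32$. At every other point of $\CC$ we have $\min(f_{11},-f_{22})\ge\frac1{10}$, and \eqref{e:hat} bounds $D^2\hat f$. This proves (b), with $C_0$ independent of $\delta$ and $\eps$.

Now take $Z=2C_0+1$ and fix $\delta$ so that Lemma \ref{l:fhyp} holds. From here on the constants may depend on $\delta$, but not on $\eps$. By Lemma \ref{l:legendre}, $V$ is hyperbolic on $\{|z|\le Z\}$. It is also hyperbolic outside $B_{3/4}$, where it equals $T$. The remaining pairs have $|z_p|>Z$ and $q\in B_1$. For them, $D^2V(q)-D^2T(p)$ is indefinite by (b): either its first two diagonal entries have opposite signs, or they are dominated by the $(1,2)$ entry. This proves (a).

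Lemma \ref{l:est} and \eqref{e:diag} give $\hat f_{11}\le1/\eps$ and $\hat f_{22}\ge-1/\eps$ everywhere. This is (c).

For the last two properties we need the shape of $V$ near the origin. Let
\[ t=\eps^{1/(d-2)},\qquad\theta=\frac\rho{\eps t},\qquad\eta=\frac\theta t . \]
Our choice of $d$ makes $\eta\to0$ as $\eps\to0$. For small $\eps$, in the unit ball,
\[ \tilde f(w,z):=\frac{f(tw,\eps z)}{\eps t^2}=J+\frac{T+2\eps z^2J}{1+\eps^2z^2}+(\delta-\eps)r_0^{2-d}\phi(w), \]
where $\phi$ is the polynomial of Lemma \ref{l:psi}. These functions are bounded in $C^5(B_1)$ uniformly in $\eps$, and their Taylor polynomial of order three is $J+T$. By the inverse function theorem, their Legendre transforms are uniformly bounded in $C^4$ on a fixed ball $B_{\varrho_0}$. The transforms have the same Taylor polynomial of order three as $P_{1/(1+iz)}$, which is again $J+T$. Undoing the scaling, we find
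\begin{equation}\label{e:rem}
\bar V(p)=T(p)+\frac{R(\theta w,\theta tz)}{\theta^3t},\qquad|D^jR(\xi)|\le C|\xi|^{4-j}\quad(j\le3),
\end{equation}
as long as $\xi=(\theta w,\theta tz)$ lies in $B_{\varrho_0}$. On bounded sets the last term is $O(\eta)$ in $C^3$, which proves (d).

We claim that for every $\varrho>0$ there is an $h>0$ such that, for small $\eps$,
\begin{equation}\label{e:drop}
|\xi|>\varrho\qquad\Longrightarrow\qquad\bar V_{11}(p)\le-\frac h{\eps\mu}\quad\text{and}\quad\bar V_{22}(p)\ge\frac h{\eps\mu}.
\end{equation}
Suppose that the first inequality fails, with $h\le\frac12$. Let $(w',z')$ be the point that the Legendre diffeomorphism sends to $\rho p$. By \eqref{e:diag}, at this point
\[ f_{11}+f_{12}^2/|f_{22}|\le(1+2h)\eps . \]
Lemma \ref{l:est} forces $(w',z')\in\CC$, $|z'|\le\frac14$ and $b(w')\le Ch\eps$. Then \eqref{e:upper} gives $|f_{22}|\le C\eps$, so $f_{12}^2\le Ch\eps^2$ and $|z'|\le C\sqrt h\,\eps$. Thus $(w'/t,z'/\eps)$ is as small as we wish when $h$ is small. So is its image under $(\nabla_w\tilde f,z)$, which is $\xi$. The second inequality is symmetric, and the claim follows.

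We can now prove (e). Suppose that $N=D^2\bar V(p)-M$ is not indefinite, with $|M|\le C_*$. Let $\varrho<\varrho_0$ be a small constant, to be chosen independently of $C_*$. Since $\eps\mu\to0$, \eqref{e:drop} shows that $|\xi|\le\varrho$ for small $\eps$. By \eqref{e:rem}, the entries of $N-D^2T(p)$ are bounded by
\[ C_*+\frac{C|\xi|^2}{\theta t},\qquad C_*+\frac{C|\xi|^2}{\theta},\qquad C_*+\frac{C|\xi|^2t}{\theta} \]
in the $ww$, $wz$ and $zz$ positions respectively. The matrix $D^2T(p)$ has zero diagonal, and its other entries are $z$, $y$ and $x$. Hence the inequalities $N_{ij}^2\le N_{ii}N_{jj}$ give
\begin{equation}\label{e:wz}
|z|\le C\Big(C_*+\frac{|\xi|^2}{\theta t}\Big),\qquad|w|\le C\Big(C_*+\frac{|\xi|^2}\theta+\frac{\sqrt{C_*}\,|\xi|}{\sqrt{\theta t}}\Big).
\end{equation}
It follows that
\[ |\xi|\le\theta|w|+\theta t|z|\le C\big(C_*\theta+|\xi|^2+\sqrt{C_*\eta}\,|\xi|\big). \]
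We choose $\varrho$ with $C\varrho\le\frac14$. For small $\eps$ the last two terms can be absorbed, so $|\xi|\le CC_*\theta$ and $|\xi|^2/(\theta t)\le CC_*^2\eta\le1$. Now \eqref{e:wz} says that $|p|\le CC_*$, which proves (e).
\end{proof}

\section{A self-similar function}

The goal of this section is the following result. Its function $U$ will be our singular solution.

\begin{prop}\label{p:U}
For every $\alpha\in(0,1]$ there are $\rho\in(0,\frac1{100})$ and a function $U\in C^1(\R^3)$, smooth away from the origin, with the following properties. We write $\mu=\rho^{\alpha-1}$, and $\HH$ for the closure of $D^2U(\R^3\setminus\{0\})$.
\begin{itemize}
\item[(a)] $U(\rho p)=\mu\rho^2U(p)$.
\item[(b)] $U=T+J_0$ in $B_{10}\setminus B_1$, where $J_0$ is a quadratic form.
\item[(c)] $\lmax(X-Y)\ge c|X-Y|$ for all $X,Y\in\HH$.
\item[(d)] If $\alpha<1$, then $D^2U$ is an embedding of $\R^3\setminus\{0\}$ with image $\HH\setminus\{0\}$. If $\alpha=1$, it is an embedding of the compact quotient $(\R^3\setminus\{0\})/(p\sim\rho p)$ with image $\HH$.
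\end{itemize}
\end{prop}

We first nest copies of $V$ inside one another. Choose $L_1\ge10$ so large that Proposition \ref{p:special}(e) holds with $C_*=C_0$ and $L=L_1$, and that $D^2T(p)-M$ is indefinite whenever $|p|\ge L_1$ and $|M|\le C_0+1$. Let
\[ V^\flat=T+\big(1-\chi(|p|/L_1)\big)(\bar V-T), \]
and define $\Psi$ by
\[ (T+\Psi)(\rho p)=\rho^2\big(KJ(p)+\mu V^\flat(p)\big). \]
Thus $T+\Psi=V$ outside $B_{2L_1\rho}$. The function $\Psi$ is even in $w$, it is supported in $\overline B_{3/4}$, and
\begin{equation}\label{e:core}
\Psi=KJ+(\mu/\rho-1)T\qquad\text{in }B_{L_1\rho}.
\end{equation}
The sum
\[ W=T+\sum_{k\ge0}\mu^k\rho^{2k}\Psi(p/\rho^k) \]
is locally finite away from the origin. It satisfies $W(\rho p)=\rho^2(KJ+\mu\bar W)(p)$, where $\bar W=V^\flat+W-T$. Note that $\bar W=W$ in $B_{L_1}$ and $\bar W=V^\flat$ outside $B_1$.

\begin{lemma}\label{l:W}
If $\eps$ is small, $W$ is hyperbolic on $\R^3\setminus\{0\}$, and $W_{11}\ge-C_0$ and $W_{22}\le C_0$ there.
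\end{lemma}

\begin{proof}
We first check that the alternative of Proposition \ref{p:special}(b) holds for $W$ in $B_1\setminus\{0\}$. Outside $B_{2L_1\rho}$ we have $W=V$. In $B_{2L_1\rho}\setminus B_\rho$ we have $W_{11}\ge K-\mu\ge\frac12$, by part (d). For $p\in B_1$,
\[ W_{11}(\rho p)=K+\mu W_{11}(p)\ge K-\mu C_0\ge\tfrac12 \]
by induction on the annuli $B_{\rho^k}\setminus B_{\rho^{k+1}}$, since $K/\mu\to\infty$. The same applies to $-W_{22}$. This also proves the last assertion of the lemma.

Because $\bar W=W$ in $B_{L_1}$, any pair of points can be rescaled until one of them leaves $B_{L_1\rho}$. So it is enough to prove (H1) and (H2) for $\bar W$ at points $p,q$ with $|p|\ge\max(|q|,L_1)$. There are three cases.

If $|q|\ge2L_1$, then $\bar W=\bar V$ at both points, and $\bar V$ is hyperbolic.

Let $1\le|q|<2L_1$. Then $|D^2\bar W(q)|\le3L_1+1$. Let $L_2\ge2L_1$ be the radius that part (e) gives for $C_*=3L_1+1$. If $|p|\ge L_2$, we apply (e). Otherwise both points lie in $B_{L_2}$, where $V^\flat$ is hyperbolic by (d) and Lemma \ref{l:open}. These two cases also give (H2).

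Let $|q|<1$. By (c) and (d), $\bar W_{11}(p)\le\frac14$ and $\bar W_{22}(p)\ge-\frac14$. So the difference of the Hessians is indefinite if $W_{11}(q)\ge\frac12$ and $W_{22}(q)\le-\frac12$. Otherwise $|D^2W(q)|\le C_0$. We then use (e) if $|p|\ge2L_1$, and (d) with the choice of $L_1$ if $|p|<2L_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:U}]
Fix $\eps$ small, and assume first that $\alpha<1$. Let $\kappa=K/(\mu-1)$, so that $\kappa>C_0+1$, and set $U=W+\kappa J$ in $B_{L_1}$. This function satisfies (a), and we use (a) to extend it to $\R^3$. It is hyperbolic on $\R^3\setminus\{0\}$. In $B_1\setminus\{0\}$ we have $U_{11}\ge1$ and $U_{22}\le-1$. Hence $|D^2U(p)|$ is comparable to $|p|^{\alpha-1}$, and (d) follows.

To prove (c) for the Hessians at $p$ and $q$ with $|q|\le|p|$, we rescale so that $\rho\le|q|<1$. If $|p|$ is large, then $D^2U(p)$ is small, while $D^2U(q)$ stays in a compact set of indefinite matrices. The remaining pairs lie in a compact set, and Lemma \ref{l:open} applies.

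Now let $\alpha=1$, so that $\mu=1$. The Hessian of $W$ moves by $KD^2J$ at each scale. We bend this straight path into a closed loop by rotating slightly at each step. For a large integer $N$ let
\[ \zeta=e^{2\pi i/N},\quad\Theta(w,z)=\frac1\rho\big(e^{\pi i/N}w,z\big),\quad\kappa=\frac K{\zeta-1},\quad\gamma=\frac{1-\rho}{\zeta-\rho}, \]
and define
\[ U=P_{\kappa-i\gamma z}+\sum_{k\ge0}\rho^{2k}\Psi(\Theta^kp)\qquad\text{in }B_{L_1}\setminus\{0\}. \]
We have $\zeta\kappa=\kappa+K$ and $\zeta\gamma/\rho=\gamma+1/\rho-1$. By \eqref{e:core}, this means that $U(p)=\rho^2U(\Theta p)$ for $|p|<L_1\rho$. We use this identity to extend $U$ to $\R^3$. Since $U$ is even in $w$, we get $U(\rho^Np)=\rho^{2N}U(p)$. Moreover $U-P_\kappa\to W$ in $C^3_{loc}(B_{L_1}\setminus\{0\})$ as $N\to\infty$.

Say that $p$ has level $k\in\mathbb Z$ if $\rho<|\Theta^kp|\le1$. At such a point,
\[ |D_w^2U(p)-D_w^2P_{\zeta^k\kappa}|\le C \]
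with $C$ independent of $N$. Let $p$ and $q$ have levels $j$ and $k$. After multiplying $q$ by a power of $\rho^N$, we may assume that $|j-k|\le N/2$. The eigenvalues of $D_w^2(P_{\zeta^j\kappa}-P_{\zeta^k\kappa})$ are $\pm|\kappa||\zeta^j-\zeta^k|$, and
\[ |\kappa||\zeta^j-\zeta^k|\ge\tfrac2\pi K|j-k| . \]
So $D^2U(p)-D^2U(q)$ is indefinite if $|j-k|>j_0$, for some $j_0$ independent of $N$. If $|j-k|\le j_0$, a power of $\Theta$ takes both points to the annulus $\{\rho^{j_0+1}\le|p|\le1\}$. There $U$ is hyperbolic for large $N$, by Lemmas \ref{l:open} and \ref{l:W}.

Thus (H1) and (H2) hold on the compact quotient by $p\sim\rho^Np$. This gives (d), and the argument of Lemma \ref{l:open} gives (c). We rename $\rho^N$ as $\rho$. To obtain (b), we rotate $w$ so that $\gamma$ becomes positive, and divide $U$ by $|\gamma|$.

In both cases (a) implies $|\nabla U|\le C|p|^\alpha$, so $U$ is $C^1$ at the origin.
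\end{proof}

\section{A linear estimate}

We now describe a diagonal operator whose solutions are almost multilinear. The associated diffusion runs fast in each coordinate until that coordinate becomes large, so it tends to leave a cube through the corners.

Let $Q=(-5,5)^3$, and note that $\overline Q\subset B_9$. For $m\ge1$ choose a smooth function $\beta:\R\to[\frac1m,1]$ that equals $\frac1m$ on $[-3,3]$ and $1$ outside $(-4,4)$. Set
\[ a_m(p)=\operatorname{diag}\Big(\frac1{\beta(x)},\frac1{\beta(y)},\frac1{\beta(z)}\Big). \]
A function is \emph{multilinear} if it is affine in each of $x,y,z$ separately.

\begin{lemma}\label{l:filter}
Let $h\in C(\overline Q)\cap C^2(Q)$ solve $\tr(a_mD^2h)=0$ in $Q$, with $|h|\le1$. There is a multilinear function $\ell$ such that
\[ \|h-\ell\|_{C^2(\overline B_2)}\le C/m , \]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
It is enough to show that $|h_{xx}|+|h_{yy}|+|h_{zz}|\le C/m$ in $(-3,3)^3$. Indeed, linear interpolation in one variable at a time then gives a multilinear $\ell$ with $|h-\ell|\le C/m$ in that cube. The function $h-\ell$ is harmonic there, so the $C^2$ bound follows.

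The edges of $Q$ have zero harmonic measure for this operator. Hence $h$ is a locally uniform limit of sums of six solutions, each bounded by $1$, with smooth boundary values compactly supported in one open face. We may therefore assume that $h$ is such a solution, for the face $x=5$.

Let $\varphi_j$ be the Dirichlet eigenfunctions of $-\varphi''=\nu\beta\varphi$ in $(-5,5)$, with eigenvalues $\nu_j$, normalized by $\int\beta\varphi_j^2=1$. Since $\beta\le1$, we have $\nu_j\ge(\pi j/10)^2$. Since $\int(\varphi_j')^2=\nu_j$, we have $|\varphi_j|\le C\sqrt{\nu_j}$. Separating variables,
\[ h=\sum_{j,k}c_{jk}\,\theta_{jk}(x)\varphi_j(y)\varphi_k(z),\qquad|c_{jk}|\le10, \]
where $\theta_{jk}''=(\nu_j+\nu_k)\beta\,\theta_{jk}$, $\theta_{jk}(-5)=0$ and $\theta_{jk}(5)=1$. The function $\theta_{jk}$ is increasing, and $\beta=1$ on $[4,5]$. Therefore
\[ 0\le\theta_{jk}\le\frac1{\cosh\sqrt{\nu_j+\nu_k}}\qquad\text{on }[-5,4]. \]
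In $(-3,3)^3$, a pure second derivative multiplies each term of the series by a factor of size at most $(\nu_j+\nu_k)/m$. So the pure second derivatives of $h$ are bounded there by
\[ \frac Cm\sum_{j,k}(\nu_j+\nu_k)^2e^{-\sqrt{\nu_j+\nu_k}}\le\frac Cm\sum_{j,k}e^{-c(j+k)}\le\frac Cm . \qedhere \]
\end{proof}

\section{The operator}

Let $U$ be the function of Proposition \ref{p:U}. We construct an equation for $U$ whose linearization in $Q\setminus B_2$ has the coefficients $a_m$. It has the form
\begin{equation}\label{e:F}
F(M)=\sup_{X\in\Sigma}\ \inf_{I\le a\le\Lambda_0I}\tr\big(a(M-X)\big).
\end{equation}

\begin{lemma}\label{l:F}
For every $m$ there are a set of matrices $\Sigma$ and a constant $\Lambda_0$ such that \eqref{e:F} is finite, has ellipticity constants $1,\Lambda_0$, and has the following properties.
\begin{itemize}
\item[(a)] $\mu\Sigma=\Sigma$, and so $F(\mu M)=\mu F(M)$. If $\alpha=1$, then $\Sigma$ is compact. If $\alpha<1$, then $F(0)=0$.
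\item[(b)] $F(D^2U)=0$ in $\R^3$ in the viscosity sense.
\item[(c)] Let $p\in\overline Q\setminus B_2$, $|N|\le C$ and $|\tr(a_m(p)N)|\ge c>0$. Then $F(D^2U(p)+\tau N)$ has the sign of $\tr(a_m(p)N)$ for all positive $\tau$ below a threshold that is independent of $p$ and $N$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $\eta>0$ let $\Sigma_0$ be the set of matrices $D^2U(p)+E$, where $p\in\overline B_9\setminus B_{3/2}$ and $E$ is diagonal, with $\tr(a_m(p)E)=0$ and $|E|\le\eta$. Let
\[ \Sigma=\HH\cup\bigcup_{k\in\mathbb Z}\mu^k\Sigma_0 . \]
We claim that $\lmax(X-Y)\ge c|X-Y|$ for all $X,Y\in\Sigma$. We prove this for $X-Y$ and $Y-X$ together. By Proposition \ref{p:U}(c) and scaling, we may assume that $X=D^2U(p)+E\in\Sigma_0$. Write $Y=Y_0+E'$ according to the definition of $\Sigma$, so that $Y_0\in\HH$ and $|E'|\le C\eta(1+|Y_0|)$.

Suppose that $Y_0$ is not the Hessian of $U$ at a point of $B_{10}\setminus\overline B_1$. Then $|D^2U(p)-Y_0|\ge c(1+|Y_0|)$ by Proposition \ref{p:U}(d). For small $\eta$ the claim follows from Proposition \ref{p:U}(c).

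Otherwise $Y_0=D^2U(q)$ with $q$ in that shell. By Proposition \ref{p:U}(d), either $E'=0$ or $Y\in\Sigma_0$. So $E'$ is diagonal, $|E'|\le\eta$ and $\tr(a_m(q)E')=0$. Since $U=T+J_0$ in the shell, $X-Y=D^2T(p-q)+E-E'$. Hence $|X-Y|\ge|p-q|$, and
\[ \big|\tr\big(a_m(p)(X-Y)\big)\big|=\big|\tr\big((a_m(q)-a_m(p))E'\big)\big|\le C(m)\,\eta\,|X-Y| . \]
As $I\le a_m\le mI$, the claim follows for small $\eta$.

By the claim we can choose $\Lambda_0$ so that $\Mm(X-Y)\le0$ for all $X,Y\in\Sigma$, with ellipticity constants $1,\Lambda_0$. Then $F$ vanishes on $\Sigma$. Being a supremum of translates of $\Mm$ that is finite at one point, it is finite everywhere and uniformly elliptic. Part (a) is now clear.

The equation in (b) holds classically away from the origin. Suppose that $U-\varphi$ has a strict local maximum at $0$, with $\varphi\in C^2$. For small $e\ne0$, the function $U-\varphi+e\cdot p$ has a local maximum at a point $p_e$ near $0$. We have $p_e\ne0$, because the gradient at $0$ is $e$. Thus $F(D^2\varphi(p_e))\ge0$, and we let $e\to0$. Minima are treated in the same way.

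For (c), choose $q=p+O(\tau)$ so that $D^2U(q)$ has the same off-diagonal entries as $D^2U(p)+\tau N$. Then
\[ D^2U(p)+\tau N=D^2U(q)+E+\tau\,\frac{\tr(a_m(q)N)}{\tr a_m(q)}\,I , \]
where $E=O(\tau)$ is diagonal and $\tr(a_m(q)E)=0$. For small $\tau$ we have $D^2U(q)+E\in\Sigma$, and (c) follows from ellipticity.
\end{proof}

\section{Improvement of approximation}

The next lemma is the heart of the paper. It says that a solution close to $U$ contains a smaller copy of $U$ with a smaller relative error.

\begin{lemma}\label{l:improve}
There are constants $m$, $C$ and $\tau_0>0$ such that the operator $F$ of Lemma \ref{l:F} has the following property. Let $0<\tau\le\tau_0$, and let $u$ satisfy
\[ F(D^2u)=0\quad\text{and}\quad|u-U|\le\tau\qquad\text{in }B_9 . \]
Then there are a point $q$, a radius $r$ and an affine function $l$ with
\begin{equation}\label{e:gauge}
|q|+|r/\rho-1|+\|l\|_{L^\infty(B_1)}\le C\tau ,
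\end{equation}
such that
\[ \Big|\frac{(u-l)(q+rp)}{\mu r^2}-U(p)\Big|\le\frac\tau4\qquad\text{for }p\in B_{10}. \]
\end{lemma}

\begin{proof}
We will choose $m$ at the end, and the constants $C$ and $C_1$ below do not depend on it. It suffices to take solutions $u_k$ with $|u_k-U|\le\tau_k\to0$ and to prove the conclusion along a subsequence.

The functions $v_k=(u_k-U)/\tau_k$ are bounded by $1$ and satisfy the homogeneous Pucci inequalities. So a subsequence converges uniformly on $\overline Q$ to a continuous function $v$. Let $h$ solve $\tr(a_mD^2h)=0$ in $Q$ with $h=v$ on $\partial Q$. Let $\ell$ be the multilinear function of Lemma \ref{l:filter}. We write
\[ \ell=c_0T+e\cdot\nabla T+\text{an affine function}, \]
with coefficients bounded by $C$.

The symmetries of the equation can reproduce $\ell$ exactly. Let $\gamma_k=1+\tau_kc_0$ and $q_k=-\tau_ke/\gamma_k$. For large $k$ and $p\in B_9\setminus B_{3/2}$,
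\[ \gamma_k^{-2}U\big(\gamma_k(p-q_k)\big)=J_0(p-q_k)+\gamma_kT(p-q_k). \]
The right side differs from $U+\tau_k\ell$ by an affine function of size $C\tau_k$. So there is an affine function $l_k$ of that size such that
\[ U_k:=\gamma_k^{-2}U\big(\gamma_k(\,\cdot-q_k)\big)+l_k\quad\text{equals}\quad U+\tau_k\ell\quad\text{in }B_9\setminus B_{3/2}. \]
Also, $U_k$ is a solution in $\R^3$.

Consider the barrier
\[ \Phi=h-\ell+\frac{C_1}m\big(76-|p|^2\big). \]
By Lemma \ref{l:filter}, we can fix $C_1$ so that $D^2\Phi$ is negative definite in $\overline B_2$. We claim that, for large $k$,
\begin{equation}\label{e:barrier}
u_k-U_k\le\tau_k\Phi\qquad\text{in }\overline Q .
\end{equation}
If not, $(u_k-U_k)/\tau_k-\Phi$ has a positive maximum at some point $p_k$, for infinitely many $k$. Near $\partial Q$ this function converges uniformly to $v-h-\frac{C_1}m(76-|p|^2)$, which is negative on $\partial Q$. So the points $p_k$ stay in a compact subset of $Q$.

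If $p_k\in B_2$, we use that $u_k-U_k$ is a difference of two solutions. This gives $\Mp(D^2\Phi(p_k))\ge0$, which contradicts the concavity of $\Phi$.

If $p_k\notin B_2$, then $U+\tau_k(\ell+\Phi)$ plus a constant touches $u_k$ from above at $p_k$. Hence
\[ F\big(D^2U(p_k)+\tau_kN_k\big)\ge0,\qquad N_k=D^2h(p_k)-\frac{2C_1}mI . \]
The matrices $N_k$ are bounded and $\tr(a_m(p_k)N_k)\le-6C_1/m$. For large $k$ this contradicts Lemma \ref{l:F}(c), and \eqref{e:barrier} is proved.

The corresponding lower bound is obtained in the same way. Thus $|u_k-U_k|\le C\tau_k/m$ in $B_2$. Let $r_k=\rho/\gamma_k$. Proposition \ref{p:U}(a) gives $(U_k-l_k)(q_k+r_kp)=\mu r_k^2U(p)$, and $q_k+r_kB_{10}\subset B_2$. Therefore
\[ \Big|\frac{(u_k-l_k)(q_k+r_kp)}{\mu r_k^2}-U(p)\Big|\le\frac{C\tau_k}{m\rho^2}\qquad\text{in }B_{10}. \]
Since $\rho$ was fixed before $m$, we can take $m=4C/\rho^2$.
\end{proof}

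From now on $F$ is the operator with this value of $m$.

\section{Persistent singularities}

We can now prove the main theorem.

\begin{thm}\label{t:main}
There is a uniformly elliptic operator $F(M)$ in dimension three with the following property. For all $0<\lambda\le\Lambda$ there is a $\delta>0$ such that, if $G(M,p)$ has ellipticity constants $\lambda,\Lambda$ and
\begin{equation}\label{e:near1}
|G(M,p)-F(M)|\le\delta\qquad\text{for }|M|\le1/\delta,\ p\in B_1,
\end{equation}
and if $u\in C(\overline B_1)$ satisfies
\begin{align*}
G(D^2u,p)&=0&&\text{in }B_1,\\
|u-xyz|&\le\delta&&\text{on }\partial B_1,
\end{align*}
then there is a point of $B_1$ at which $u$ is not twice differentiable.
\end{thm}

The same proof gives persistent blow-up of the Hessian.

\begin{thm}\label{t:blowup}
For every $\alpha\in(0,1)$ there is a uniformly elliptic operator $F(M)$ in dimension three for which Theorem \ref{t:main} holds with \eqref{e:near1} replaced by
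\begin{equation}\label{e:near2}
|G(M,p)-F(M)|\le\delta(1+|M|)\qquad\text{for all }M\text{ and }p\in B_1,
\end{equation}
and with the conclusion that $u$ is not $C^{1,\alpha}$ at some point of $B_1$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:blowup}]
For the first theorem we use the previous sections with exponent $1$, so that $\mu=1$. For the second we use them with exponent $\alpha/2$, so that $\mu=\rho^{\alpha/2-1}$. We prove the statements in $B_9$, with boundary values near $U=T+J_0$. The substitutions
\begin{equation}\label{e:normal}
u\mapsto9^{-3}(u-J_0)(9\,\cdot),\qquad F\mapsto\tfrac19F(9M+D^2J_0)
\end{equation}
then give the stated form, with a different $\delta$. We call $G$ \emph{admissible} if it has ellipticity constants $\lambda,\Lambda$ and satisfies \eqref{e:near1} or \eqref{e:near2}, respectively, for $p\in B_9$.

Fix $\tau\le\tau_0$ so small that $C\tau\le\frac1{10}$ in \eqref{e:gauge}, and that the distance in $L^\infty(B_9)$ from $U$ to the quadratic polynomials exceeds $2\tau$. For the second theorem we also require
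\begin{equation}\label{e:tau}
(1-C\tau)^{\alpha-1}\rho^{\alpha/2}<1 .
\end{equation}

We first show that $|u-U|\le\tau$ in $B_9$ when $\delta$ is small. Let $u_k$ solve admissible equations with $\delta_k\to0$. The functions $u_k-T-J_0$ satisfy the Pucci inequalities with bounded right hand side. Hence
\[ |u_k-T-J_0|\le\delta_k+C(81-|p|^2). \]
Together with the interior equicontinuity, this shows that a subsequence converges uniformly on $\overline B_9$. The limit solves $F=0$ with the boundary values of $U$, so it is $U$.

Next we claim the following for small $\delta$. If $u$ solves an admissible equation and $|u-U|\le\tau$ in $B_9$, then there are $q,r,l$ as in \eqref{e:gauge} such that
\[ \tilde u(p)=\frac{(u-l)(q+rp)}{\mu r^2} \]
satisfies $|\tilde u-U|\le\tau$ in $B_9$. Otherwise there would be counterexamples $u_k$ with $\delta_k\to0$. A subsequence converges locally uniformly to a solution of $F=0$ that is within $\tau$ of $U$. The $q,r,l$ that Lemma \ref{l:improve} gives for the limit then work for $u_k$ when $k$ is large, a contradiction.

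The function $\tilde u$ solves the equation with operator $\mu^{-1}G(\mu M,q+rp)$. This operator is admissible \emph{with the same $\delta$}, because $\mu\ge1$ and $F(\mu M)=\mu F(M)$. So the claim can be iterated. We obtain points $q_k$, radii $r_k$ and affine functions $l_k$, with $q_0=0$, $r_0=1$ and
\[ |q_{k+1}-q_k|\le C\tau r_k,\qquad\Big|\frac{r_{k+1}}{\rho r_k}-1\Big|\le C\tau, \]
such that
\begin{equation}\label{e:iter}
\Big|\frac{(u-l_k)(q_k+r_kp)}{\mu^kr_k^2}-U(p)\Big|\le\tau\qquad\text{for }p\in B_9 .
\end{equation}
The points $q_k$ converge to some $q_*\in B_1$, and $|q_*-q_k|\le r_k$.

Let $\mu=1$. If $u$ were twice differentiable at $q_*$, then \eqref{e:iter} would place $U$ within $\tau+o(1)$ of a quadratic polynomial. This is false by the choice of $\tau$.

Let $\mu>1$. If $u$ were $C^{1,\alpha}$ at $q_*$, then \eqref{e:iter} would give $\tau\mu^kr_k^2\le Cr_k^{1+\alpha}$. Hence
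\[ \rho^{k(\alpha/2-1)}=\mu^k\le Cr_k^{\alpha-1}\le C\big((1-C\tau)\rho\big)^{k(\alpha-1)} . \]
For large $k$ this contradicts \eqref{e:tau}.
\end{proof}

In the following corollaries $F$ is the operator of Theorem \ref{t:main}. After \eqref{e:normal} it still has the form \eqref{e:F}, with $\Sigma$ compact.

\begin{cor}\label{c:generic}
There is a real analytic, uniformly elliptic operator $G(M)$ in dimension three, and a nonempty open set of boundary values in $C(\partial B_1)$, for which the solution of $G(D^2u)=0$ is not in $C^2(B_1)$. For every $\alpha\in(0,1)$, one can choose $G$ so that these solutions are not in $C^{1,\alpha}_{loc}(B_1)$.
\end{cor}

\begin{proof}
The convolution of a uniformly elliptic operator with a narrow Gaussian is real analytic, has the same ellipticity constants, and is uniformly close to the operator. Apply Theorems \ref{t:main} and \ref{t:blowup}.
\end{proof}

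\begin{cor}\label{c:finite}
There are finitely many positive definite $3\times3$ matrices $a_j$ and constants $f_{ij}$ such that the solution of
\[ \max_i\min_j\big(\tr(a_jD^2u)+f_{ij}\big)=0\qquad\text{in }B_1 \]
is not in $C^2(B_1)$, for all boundary values uniformly close to $xyz$.
\end{cor}

\begin{proof}
Both the supremum and the infimum in \eqref{e:F} range over compact sets. Replacing them by fine finite subsets $\{X_i\}$ and $\{a_j\}$ preserves the ellipticity constants and gives \eqref{e:near1}. We set $f_{ij}=-\tr(a_jX_i)$.
\end{proof}

\begin{cor}\label{c:gap}
Let $u_0$ solve $F(D^2u_0)=0$ in $B_1$ with boundary values $xyz$. Then $u_0\in C^{1,1}$, and the following hold.
\begin{itemize}
\item[(a)] There is a $\delta>0$ such that every $u\in C^2(B_1)\cap C(\overline B_1)$ satisfies
\[ \sup_{B_1}|F(D^2u)|+\sup_{\partial B_1}|u-u_0|\ge\delta . \]
\item[(b)] Let $G_k\to F$ locally uniformly, with common ellipticity constants. Then $u_0$ is not a locally uniform limit of $C^2$ solutions of $G_k(D^2u_k)=0$ in any neighborhood of the origin.
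\end{itemize}
\end{cor}

\begin{proof}
We have $u_0=9^{-3}(U-J_0)(9\,\cdot)$. So $u_0\in C^{1,1}$ and $u_0(\rho p)=\rho^2u_0(p)$. For (a), apply Theorem \ref{t:main} to $G(M,p)=F(M)-F(D^2u(p))$. For (b), apply it to $\rho^{-2j}u_k(\rho^j\,\cdot)$, with $j$ fixed and large and $k\to\infty$.
\end{proof}

\begin{remark}
Corollary \ref{c:gap} shows that the nonlocal terms in the approximations of \cite{CS3} cannot be replaced by differential ones with bounded ellipticity. It also shows that the $C^{1,1}$ regularity of the approximations in \cite{Kr} cannot be improved to $C^2$. The supremum norm in (a) is essential: mollifying $u_0$ makes $F(D^2u)$ small in $L^q$ for every finite $q$.
\end{remark}

\begin{remark}
Adding variables on which the solution does not depend turns Corollary \ref{c:finite} into a finite game with a nonclassical solution in every dimension $n\ge3$. We do not claim that the singularity is persistent for $n\ge4$.
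\end{remark}

\section{Integro-differential equations}

We finish with the equations of \cite{CS1}. For $I\le a\le\Lambda_0I$ and $\frac32\le\sigma<2$ let
\[ L_a^\sigma u(p)=\frac{3(2-\sigma)}{4\pi\sqrt{\det a}}\int_{\R^3}\frac{u(p+h)+u(p-h)-2u(p)}{|a^{-1/2}h|^{3+\sigma}}\,dh . \]
If $u$ is bounded and $C^2$ near $p$, this converges to $\tr(aD^2u(p))$ as $\sigma\to2$, uniformly in $a$. As in Section 6 of \cite{CS1}, we associate to \eqref{e:F} the operator
\begin{equation}\label{e:I}
I_\sigma u=\sup_{X\in\Sigma}\ \inf_{I\le a\le\Lambda_0I}\big(L_a^\sigma u-\tr(aX)\big).
\end{equation}
It is translation invariant, and it is elliptic with respect to a class of smooth homogeneous kernels, with constants independent of $\sigma$. So the $C^{1,\alpha}$ theorem of \cite{CS1} applies to it, with some exponent that depends on $\Lambda_0$. The next result shows that no exponent works for all ellipticity constants, even for generic data.

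\begin{thm}\label{t:nonlocal}
For every $\alpha\in(0,1)$ there are $\Sigma$, $\Lambda_0$, $\sigma_0<2$, $\delta>0$ and $g_0\in C_c^\infty(\R^3)$ with the following property. If $\sigma\in(\sigma_0,2)$ and $g$ is continuous with $|g-g_0|\le\delta$, then the viscosity solution of
\begin{align*}
I_\sigma u&=0&&\text{in }B_1,\\
u&=g&&\text{in }\R^3\setminus B_1
\end{align*}
is not $C^{1,\alpha}$ at some point of $B_1$.
\end{thm}

We use three known facts, which apply because $I_\sigma0=F(0)=0$ for the operators below.
\begin{itemize}
\item The Dirichlet problem in a ball has a continuous solution for bounded continuous data, and the comparison principle holds \cite{CS1,FRRO}.
\item Uniformly bounded functions with $|I_\sigma u|\le1$ in a ball are locally equicontinuous there, uniformly in $\sigma\in[\frac32,2)$ \cite{CS1}.
\item For fixed smooth and compactly supported exterior data, the solutions have a modulus of continuity up to the boundary that is uniform in $\sigma\in[\frac32,2)$ \cite[Theorem 32]{CS2}.
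\end{itemize}

\begin{lemma}\label{l:limit}
Let $u_k$ be uniformly bounded in $\R^3$, with $|I_{\sigma_k}u_k|\le\delta_k$ in $B_9$, where $\sigma_k\to2$ and $\delta_k\to0$. Then a subsequence converges locally uniformly in $B_9$ to a solution of $F(D^2u)=0$.
\end{lemma}

\begin{proof}
A convergent subsequence exists by equicontinuity. Let $\varphi$ be smooth, and let $u-\varphi$ have a strict maximum at $p$ in a closed ball $B\subset B_9$ centered at $p$. Then $u_k-\varphi$ has a maximum $c_k$ in $B$ at a point $p_k\to p$. Let $\varphi_k=\varphi+c_k$ in $B$ and $\varphi_k=u_k$ outside. We have $I_{\sigma_k}\varphi_k(p_k)\ge-\delta_k$. The part of the integral that comes from outside $B$ is $O(2-\sigma_k)$. Hence $L_a^{\sigma_k}\varphi_k(p_k)\to\tr(aD^2\varphi(p))$ uniformly in $a$, and $F(D^2\varphi(p))\ge0$. The other inequality is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nonlocal}]
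We take $U$, $F$, $\mu>1$ and $\tau$ as in the proof of Theorem \ref{t:blowup}, before the substitution \eqref{e:normal}, and we work in $B_9$. For $\delta_1>0$ let $\mathcal K_\sigma$ be the class of functions $u$, continuous in $B_{10}$, such that
\[ |u-U|\le\tau\ \text{ in }B_{10},\qquad u=0\ \text{ outside }B_{10},\qquad|I_\sigma u|\le\delta_1\ \text{ in }B_9 . \]

Suppose that $\delta_1$ and $2-\sigma$ are small. Then for every $u\in\mathcal K_\sigma$ there are $q,r,l$ as in \eqref{e:gauge} such that
\[ \tilde u(p)=\frac{(u-l)(q+rp)}{\mu r^\sigma} \]
satisfies $|\tilde u-U|\le\tau$ in $B_{10}$. This follows by compactness from Lemmas \ref{l:limit} and \ref{l:improve}, since $r^{2-\sigma}\to1$. We fix such a $\delta_1$.

The operators $L_a^\sigma$ annihilate affine functions, and $\mu\Sigma=\Sigma$. Therefore $|I_\sigma\tilde u|\le\delta_1/\mu$ in $B_9$. Since $|\tilde u(p)|\le C(1+|p|)$, setting $\tilde u$ equal to zero outside $B_{10}$ changes each $L_a^\sigma$ by at most $C(2-\sigma)$ in $B_9$. The same holds for the test functions in the definition of viscosity solution. We take $\sigma_0$ so close to $2$ that
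\[ \delta_1/\mu+C(2-\sigma_0)\le\delta_1 . \]
Then the truncation of $\tilde u$ belongs to $\mathcal K_\sigma$, and we can iterate.

We obtain \eqref{e:iter} with $r_k^\sigma$ in place of $r_k^2$. Since $r_k^\sigma\ge r_k^2$, the end of the proof of Theorem \ref{t:blowup} shows that every $u\in\mathcal K_\sigma$ fails to be $C^{1,\alpha}$ at some point of $B_1$.

It remains to start the iteration. Let $g_1\in C_c^\infty(\R^3)$ equal $T+J_0$ in $B_{10}$, and let $u_\sigma$ be the solution in $B_9$ with exterior data $g_1$. By Lemma \ref{l:limit}, the boundary modulus of continuity, and uniqueness for $F$, we have $u_\sigma\to U$ uniformly in $B_{10}$ as $\sigma\to2$. Let $u$ be the solution with exterior data $g$, where $|g-g_1|\le\tau/2$. By comparison, $|u-U|\le\tau$ in $B_{10}$ when $\sigma$ is close to $2$. As before, the truncation of $u$ belongs to $\mathcal K_\sigma$.

Finally, the substitution $u\mapsto9^{-\sigma}u(9\,\cdot)$ preserves the equation and takes $B_9$ to $B_1$. The theorem follows with $g_0=g_1(9\,\cdot)/81$ and $\delta=\tau/400$, after increasing $\sigma_0$ once more.
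\end{proof}

\end{document}
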